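\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Id}{Id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations and Remarks}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
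\newtheorem*{remark*}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Isospectral Spheres with Simple Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct isospectral, non-isometric real analytic metrics on $S^n$, $n\ge 6$, all of whose Laplace eigenvalues are simple. In particular, these metrics have no Killing fields, not even locally. The intertwining operator is a change of signs on the isotypic components of an $SO(3)$-action which is isometric for neither metric.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Two closed Riemannian manifolds are called isospectral if their Laplacians on functions have the same eigenvalues with the same multiplicities (see \cite{gordon00} for a survey). Sunada's method \cite{sunada} yields many such pairs, but they are finite covers of a common quotient and hence isometric whenever both are simply connected. The first non-isometric simply connected examples were found by Sch\"uth \cite{schueth99} with Gordon's torus method \cite{gordon94}. Isospectral metrics on spheres are due to Gordon \cite{gordon01}, Szab\'o \cite{szabo} and Sch\"uth \cite{schueth01}, who reached dimension five, and isospectral simply connected homogeneous spaces were obtained from representation theory in \cite{sutton} and \cite{ayy}. All these simply connected examples have isometry groups of positive dimension, and therefore multiple eigenvalues. A generic metric, on the other hand, has simple spectrum (\cite{uhlenbeck,bando}). This leaves the question whether isospectrality of simply connected manifolds is always tied to such a degeneracy: \emph{Are two simply connected closed manifolds with the same simple spectrum isometric?} To our knowledge this has been open, and it was not known either whether there are non-isometric isospectral metrics on a sphere without continuous symmetry. (If the pointwise Weyl counting functions are added to the data, then a metric with simple spectrum is determined, by a recent result of X.~Wang, Wyman and Xi; see the introduction of \cite{fkx}.) In this paper we answer the question in the negative. As in the version of the torus method given in \cite{schueth01}, we split the Sobolev space under a compact group and choose the intertwining map separately on each summand. In our case, however, the group does not act isometrically and the Laplacian does not preserve the summands. We only need to know which summands it couples. We prove the following.

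\begin{theorem*}
Let $n\ge 6$. Every $C^\infty$-neighbourhood of the round metric on $S^n$ contains two real analytic metrics which are isospectral, have only simple eigenvalues, and are not isometric. Moreover, no non-empty open subset of one of these spheres is isometric to an open subset of the other, and neither metric has a non-zero local Killing field.
\end{theorem*}

\begin{remark*}
The isometry groups of our metrics are finite but not trivial, since one involution survives in the construction. We have no examples on spheres of dimension $n\le 5$.
\end{remark*}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spherical Harmonics}\label{sec:harmonics}
All Laplacians in this paper are non-negative, and functions are real-valued unless stated otherwise. Let $(S^2,g_S)\subset\R^3$ be the unit sphere, $\Delta_S$ its Laplacian and $\calH_\ell$ the space of spherical harmonics of degree $\ell$. With $e_1,e_2,e_3$ the standard basis of $\R^3$, the Killing fields $L_k(x):=e_k\times x$ preserve each $\calH_\ell$, and $-\sum_kL_k^2=\Delta_S$ acts on $\calH_\ell$ as $\ell(\ell+1)$. We define an orthogonal involution $U$ of $L^2(S^2)$ by
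\begin{equation}\label{eq:U}
U|_{\calH_\ell}:=(-1)^{\lfloor \ell/2\rfloor}\Id .
\end{equation}

Consider the traceless symmetric matrices
\[
A_1:=\begin{pmatrix}0&0&1\\0&0&0\\1&0&0\end{pmatrix},\quad
A_2:=\begin{pmatrix}0&0&0\\0&0&1\\0&1&0\end{pmatrix},\quad
A_3:=\frac23\begin{pmatrix}-1&0&0\\0&-1&0\\0&0&2\end{pmatrix}
\]
and set
\[
q_i(x):=\langle A_ix,x\rangle,\qquad X_i(x):=A_ix-q_i(x)x,\qquad D_if:=X_if-\tfrac32q_if .
\]
Since $q_i\in\calH_2$ and $X_i=\frac12\grad q_i$, we have
\begin{equation}\label{eq:Xi}
\dv X_i=-3q_i,\qquad X_iq_i=2\bigl(|A_ix|^2-q_i^2\bigr).
\end{equation}

\begin{lemma}\label{lem:flip}
Let $f$ be a finite sum of spherical harmonics. Then:
\begin{enumerate}[(i)]
\item $D_iUf=-UD_if$ for $i=1,2,3$.
\item $\displaystyle\sum_i\int_{S^2}(X_if)^2=\sum_i\int_{S^2}(D_if)^2-2\int_{S^2}f^2$.
\end{enumerate}
In particular, $\sum_i\int_{S^2}(X_if)^2$ does not change if $f$ is replaced by $Uf$.
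\end{lemma}

\begin{proof}
(i) We have $\Delta_S(q_if)-q_i\Delta_Sf=6q_if-4X_if=-4D_if$. If $f\in\calH_\ell$, then $q_if\in\calH_{\ell-2}\oplus\calH_\ell\oplus\calH_{\ell+2}$, and the middle component cancels on the left hand side. Hence $D_i\calH_\ell\subset\calH_{\ell-2}\oplus\calH_{\ell+2}$. On these two spaces $U$ has the sign opposite to its sign on $\calH_\ell$.

(ii) From $(X_if)^2=(D_if)^2+\frac32q_iX_i(f^2)-\frac94q_i^2f^2$, an integration by parts and \eqref{eq:Xi} we get
\[
\int_{S^2}(X_if)^2=\int_{S^2}(D_if)^2+\int_{S^2}\Bigl(\frac{21}{4}q_i^2-3|A_ix|^2\Bigr)f^2 .
\]
Now $q_i=2x_3x_i-\frac23\delta_{i3}$, and on $S^2$
\[
\sum_iq_i^2=\frac49+\frac43x_3^2,\qquad \sum_i|A_ix|^2=\frac{13}{9}+\frac73x_3^2 .
\]
Therefore $\sum_i(\frac{21}4q_i^2-3|A_ix|^2)=-2$.
\end{proof}

\begin{remark}
Part (i) is classical in another language. The operators $L_k$ and $D_i$ belong to the action of $\mathfrak{sl}(3,\R)$ on functions on $\R^3\setminus\{0\}$ which are homogeneous of degree $-\frac32$. Up to one constant on even and one on odd functions, $U$ is the Fourier transform of such functions (compare \cite[Chapter IV]{steinweiss}), which is an intertwining operator of the type studied in \cite{knappstein}. We will not use this interpretation.
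\end{remark}

For a real symmetric $3\times3$ matrix $C=(c_{kl})$ let $L_C:=-\sum_{k,l}c_{kl}L_kL_l$. The tridiagonal argument in the next lemma is well known from the asymmetric top; compare \cite{schueth17}.

\begin{lemma}\label{lem:top}
For each $\ell$ there is a positive definite $C$ such that $L_C$ has only simple eigenvalues on $\calH_\ell$.
\end{lemma}

\begin{proof}
For $C=\diag(1+\varepsilon,1-\varepsilon,2)$ we have
\[
L_C=\ell(\ell+1)-L_3^2-\frac\varepsilon2\bigl((L_1+iL_2)^2+(L_1-iL_2)^2\bigr).
\]
Use an orthonormal basis of the complexification of $\calH_\ell$ consisting of weight vectors of $L_3$, with weights $m=-\ell,\dots,\ell$. Then $L_C$ splits into a block with even $m$ and a block with odd $m$. For $\varepsilon\ne0$ each block is a Hermitian tridiagonal matrix whose entries next to the diagonal are non-zero, so it has simple eigenvalues. For $\varepsilon=0$ the eigenvalues are $\ell(\ell+1)+m^2$, so the two blocks have no eigenvalue in common. This remains true for small $\varepsilon>0$.
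\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Laplacian}\label{sec:laplacian}
Let $(M,g)$ be a closed connected Riemannian manifold and $\calE_g(f):=\int_M|df|_g^2\dvol_g$. The eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ of $\Delta_g$ are given by
\begin{equation}\label{eq:minmax}
\lambda_k=\inf_{W}\ \sup_{f\in W\setminus\{0\}}\frac{\calE_g(f)}{\int_Mf^2\dvol_g},
\end{equation}
where $W$ runs through the $(k+1)$-dimensional subspaces of $H^1(M)$. We say that $g$ has \emph{simple spectrum} if the $\lambda_k$ are pairwise different.

We will use the following facts from analytic perturbation theory (\cite[Sections II.2.3, VII.1.3 and Theorem VII.3.9]{kato}). Let $g_\tau$, $\tau\in\R$, be metrics with a common Riemannian density whose Laplacians have the form $\Delta+\tau P+\tau^2Q$. Then the eigenvalues, with multiplicities, are the values of a sequence of real analytic functions of $\tau\in\R$. Let $\lambda$ be an eigenvalue of $\Delta$, let $\Pi$ be the orthogonal projection onto its eigenspace, and let $R$ be the operator which is $(\Delta-\lambda)^{-1}$ on $\ker\Pi$ and zero on the eigenspace. If $\Pi P\Pi=0$, then the branches with value $\lambda$ at $\tau=0$ have the form $\lambda+m_j\tau^2+O(\tau^3)$, where the $m_j$ are the eigenvalues of
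\begin{equation}\label{eq:second}
\Pi(Q-PRP)\Pi
\end{equation}
on the eigenspace. Two different analytic functions agree only on a discrete set. Hence:

\begin{proposition}\label{prop:branches}
Suppose that for each eigenvalue $\lambda$ of $\Delta$ either $\lambda$ is simple, or $\Pi P\Pi=0$ and \eqref{eq:second} has only simple eigenvalues on the eigenspace. Then $g_\tau$ has simple spectrum for all but countably many $\tau$.
\end{proposition}

We also need the first variation under a conformal change $e^{2\tau\eta}g$ in dimension $n$ (compare \cite{bando}). The derivatives at $\tau=0$ of the branches through $\lambda$ are the eigenvalues of the following bilinear form on the eigenspace:
\begin{equation}\label{eq:first}
\begin{split}
(f,f')\mapsto{}&\int_M\eta\bigl((n-2)\langle df,df'\rangle_g-n\lambda ff'\bigr)\dvol_g\\
&=-\int_M\Bigl(2\lambda\eta+\frac{n-2}2\Delta_g\eta\Bigr)ff'\dvol_g .
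\end{split}
\end{equation}
The equality follows from $\langle df,df'\rangle_g=\lambda ff'-\frac12\Delta_g(ff')$. The same statement holds on the functions invariant under a compact group which preserves $g$ and $\eta$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Sign Method for $SO(3)$-Actions}\label{sec:method}
Let $SO(3)$ act isometrically on a closed connected Riemannian manifold $(M,g)$, and let $u\colon M\to\R^3$ be a smooth equivariant map. We assume that $M^0:=\{u\ne0\}$ has full measure and that each $p\in M^0$ has the same stabilizer as $u(p)$. The word \emph{invariant} will refer to this action.

\begin{notations}\label{not:setup}
\begin{enumerate}[(i)]
\item On $M^0$ set $\rho:=|u|$, $x:=u/\rho$ and $Y:=x^{-1}(e_3)$. The action identifies $M^0$ with $Y\times S^2$. The stabilizer of a point $(y,x)$ acts trivially on $T_yY$ and fixes no non-zero vector of $T_xS^2$. Hence $g=h+r^2g_S$ for a metric $h$ and a positive function $r$ on $Y$, and all invariant functions, vector fields and $1$-forms on $M^0$ come from $Y$.

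\item We write $L_1,L_2,L_3$ also for the fundamental vector fields on $M$ and define smooth functions and vector fields on $M$ by
\[
p_i:=\langle A_iu,u\rangle,\qquad Z_i:=\sum_k\langle u\times A_iu,e_k\rangle L_k .
\]
On $M^0$ we have $p_i=\rho^2q_i$ and $Z_i=\rho^2X_i$, because $(x\times A_ix)\times x=X_i(x)$.

\item The isotypic decomposition of $L^2(M)$ is
\[
L^2(M)=\bigoplus_{\ell\ge0}L^2(Y,\mu)\otimes\calH_\ell,\qquad \mu:=r^2\dvol_h .
\]
On the $\ell$-th summand $\Delta_g$ acts as $\Delta_\ell\otimes\Id$, where $\Delta_\ell$ is given by the differential expression $\Delta_0+\ell(\ell+1)r^{-2}$.

\item Applying \eqref{eq:U} on each orbit gives an orthogonal involution of $L^2(M)$, again denoted by $U$. It commutes with $\Delta_g$ and hence restricts to an isomorphism of $H^1(M)$.
\end{enumerate}
\end{notations}

\begin{definition}\label{def:admissible}
Two triples $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ and $\beta=(\beta_1,\beta_2,\beta_3)$ of smooth invariant $1$-forms on $M$ are called \emph{admissible} if for all $i,j,k$:
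\begin{enumerate}[(i)]
\item $\langle\alpha_i,\alpha_j\rangle_g=\kappa\delta_{ij}$ for some function $\kappa$,
\item $\rho^2\alpha_i$ is coclosed with respect to $g$,
\item $\langle\alpha_i,\beta_k\rangle_g=0$.
\end{enumerate}
In this case we set $\Phi:=\sum_k\beta_k\otimes L_k+\sum_i\alpha_i\otimes Z_i$ and
\[
g_{\beta,\alpha}(V,V'):=g(V-\Phi V,V'-\Phi V').
\]
\end{definition}

Invariant $1$-forms vanish along the orbits, so $\Phi^2=0$. It follows that $g_{\beta,\alpha}$ is a Riemannian metric with the same density as $g$, and that
\begin{equation}\label{eq:energy}
\calE_{g_{\beta,\alpha}}(f)=\int_M\Bigl|df+\sum_k(L_kf)\beta_k+\sum_i(Z_if)\alpha_i\Bigr|_g^2\dvol_g .
\end{equation}
Metrics of this shape are used in \cite{schueth01} with commuting Killing fields in place of $L_k$ and $Z_i$. Here the $L_k$ do not commute and the $Z_i$ are not Killing fields.

\begin{theorem}\label{thm:sign}
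If $\alpha,\beta$ are admissible, then $(M,g_{\beta,\alpha})$ and $(M,g_{\beta,-\alpha})$ are isospectral.
\end{theorem}

\begin{proof}
Let $\calF$ be the space of smooth functions on $M$ with only finitely many non-zero isotypic components. It is preserved by $U$, and it is dense in $H^1(M)$ because it contains the eigenfunctions of $\Delta_g$. Let $V_i$ and $W_k$ be the vector fields dual to $\alpha_i$ and $\beta_k$ with respect to $g$. By \eqref{eq:energy} and conditions (i) and (iii),
\[
\calE_{g_{\beta,\pm\alpha}}=\calE_0\pm2\calE_1+\calE_2,
\]
where, all integrals being taken with respect to $\dvol_g$,
\begin{align*}
\calE_0(f)&=\int_Mf\Delta_gf+2\sum_k\int_M(L_kf)(W_kf)+\sum_{k,l}\int_M\langle\beta_k,\beta_l\rangle_g(L_kf)(L_lf),\\
\calE_1(f)&=\sum_i\int_M(Z_if)(V_if),\qquad\qquad
\calE_2(f)=\sum_i\int_M\kappa\,(Z_if)^2 .
\end{align*}

Let $f\in\calF$. The operator $U$ commutes with $\Delta_g$, with the $L_k$, with invariant vector fields and with multiplication by invariant functions. Hence $\calE_0(Uf)=\calE_0(f)$. On $M^0$ we have $\kappa(Z_if)^2=\kappa\rho^4(X_if)^2$, and $\kappa\rho^4$ is constant on each orbit. Integrating over the orbits first, we obtain $\calE_2(Uf)=\calE_2(f)$ from Lemma \ref{lem:flip}.

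To treat $\calE_1$, write $Z_if=\rho^2D_if+\frac32p_if$ on $M^0$. Since $V_i$ is tangent to $Y$, we have $V_iq_i=0$. Condition (ii) then gives $\dv(p_iV_i)=q_i\dv(\rho^2V_i)=0$ on $M^0$, and hence on $M$. Therefore
\[
\int_Mp_if\,V_if=\frac12\int_M\dv(f^2p_iV_i)=0,
\]
so that $\calE_1(f)=\sum_i\int_{M^0}\rho^2(D_if)(V_if)$. As $U$ anticommutes with $D_i$, commutes with $V_i$ and is orthogonal on each orbit, we get $\calE_1(Uf)=-\calE_1(f)$.

We have shown that $\calE_{g_{\beta,\alpha}}(Uf)=\calE_{g_{\beta,-\alpha}}(f)$ for $f\in\calF$, and by density this holds on $H^1(M)$. Since $U$ preserves the $L^2$-norm, which is the same for both metrics, the claim follows from \eqref{eq:minmax}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:examples}
We first write down admissible forms on spheres (Section \ref{subsec:spheres}). They depend on four arbitrary invariant functions, and this is enough freedom to split all multiple eigenvalues (Section \ref{subsec:simple}).

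\subsection{Metrics on spheres}\label{subsec:spheres}
Let $n\ge6$ and let $g_\can$ be the round metric on
\[
S^n=\{(u,v,z)\in\R^3\times\HH\times\R^{n-6};~|u|^2+|v|^2+|z|^2=1\}.
\]
Let $SO(3)$ act on the first component. The assumptions of Section \ref{sec:method} hold for the map $u$, and $Y$ is an open hemisphere of dimension $n-2$. Write
\[
v=v_0+v_1\mathbf i+v_2\mathbf j+v_3\mathbf k,\qquad s:=|v|^2 .
\]
Let $E_1,E_2,E_3$ be the Killing fields $(0,\mathbf iv,0)$, $(0,\mathbf jv,0)$, $(0,\mathbf kv,0)$ and let $\theta_i:=g_\can(E_i,\cdot)$. These fields are invariant and satisfy
\begin{equation}\label{eq:Ei}
g_\can(E_i,E_j)=s\delta_{ij},\qquad E_is=0,\qquad E_i\rho^2=0 .
\end{equation}

Let $\calB$ be the Banach space of invariant real power series $\sum_\gamma c_\gamma p^\gamma$ in $p\in\R^{n+1}$ with finite norm $\sum_\gamma|c_\gamma|2^{|\gamma|}$. Its elements restrict to real analytic functions on $S^n$, and the restriction map is continuous with values in $C^\infty(S^n)$. Since $\calB$ contains the invariant polynomials, its image is $C^\infty$-dense in the space of smooth invariant functions.

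Given $\omega\in\calB$, $b=(b_1,b_2,b_3)\in\calB^3$ and $\sigma,t\in\R$, set
\begin{equation}\label{eq:data}
g:=e^{2\omega}g_\can,\qquad\beta_k:=\sigma b_k\,ds,\qquad\alpha_i:=te^{-(n-2)\omega}\theta_i .
\end{equation}
Conditions (i) and (iii) of Definition \ref{def:admissible} follow from \eqref{eq:Ei}. The vector field $g$-dual to $\rho^2\alpha_i$ is $te^{-n\omega}\rho^2E_i$, and its divergence with respect to $\dvol_g=e^{n\omega}\dvol_\can$ is $te^{-n\omega}\dv_\can(\rho^2E_i)=0$. So (ii) holds as well. We denote the resulting real analytic metric $g_{\beta,\alpha}$ by $g^{\omega,b}_{\sigma,t}$. Theorem \ref{thm:sign} gives:

\begin{proposition}\label{prop:isospectral}
For all $\omega,b,\sigma,t$ the metrics $g^{\omega,b}_{\sigma,t}$ and $g^{\omega,b}_{\sigma,-t}$ on $S^n$ are isospectral.
\end{proposition}

Note that $(u,v,z)\mapsto(-u,v,z)$ is an isometry of all these metrics. It is the involution mentioned in the introduction.

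\subsection{Simplicity of the spectrum}\label{subsec:simple}
We choose $\omega$, $b$, $\sigma$ and $t$ in this order. The first step follows the usual scheme for generic simplicity (\cite{uhlenbeck,bando}).

\begin{lemma}\label{lem:omega}
There is a dense set of $\omega\in\calB$ for which every eigenspace of $e^{2\omega}g_\can$ is an irreducible $SO(3)$-module.
\end{lemma}

\begin{proof}
Let $SO(2)$ be the stabilizer of $e_3$. Each $\calH_\ell$ contains exactly one $SO(2)$-invariant line; let $P_\ell$ be a unit vector in it. It suffices to make the eigenvalues $\nu_0(\omega)\le\nu_1(\omega)\le\dots$ of the Laplacian on $SO(2)$-invariant functions simple. They depend continuously on $\omega$. By Baire's theorem we only have to show that none of the closed sets $\{\nu_j=\nu_{j+1}\}$ has an interior point.

Suppose the contrary, and choose $\omega$ in the interior of such a set so that the multiplicity $m\ge2$ of $\lambda:=\nu_j(\omega)$ is as small as possible. Then $\lambda>0$. For every $\omega'$ near $\omega$ there are exactly $m$ eigenvalues near $\lambda$, and by the choice of $m$ they all coincide. Hence for each $\eta\in\calB$ the form \eqref{eq:first} is a multiple of the $L^2$-product on the $SO(2)$-invariant eigenfunctions with eigenvalue $\lambda$. By density this is true for every smooth invariant $\eta$. The operator $2\lambda+\frac{n-2}2\Delta_g$ is invertible on the smooth invariant functions. So if $f=\varphi P_\ell$ and $f'=\varphi'P_{\ell'}$ are two orthonormal eigenfunctions for $\lambda$, then
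\[
\int_{S^n}\zeta ff'\dvol_g=0,\qquad\int_{S^n}\zeta(f^2-f'^2)\dvol_g=0
\]
for all smooth invariant $\zeta$. Such a pair exists because $m\ge2$, and $\varphi,\varphi'$ are non-zero real analytic functions on the connected manifold $Y$.

If $\ell=\ell'$, the first equation gives $\varphi\varphi'=0$, which is impossible. If $\ell\ne\ell'$, the second one gives $\varphi'=\pm\varphi$. Then $\Delta_\ell\varphi=\lambda\varphi=\Delta_{\ell'}\varphi$, and \ref{not:setup}(iii) implies $\varphi=0$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:b}
Let $\omega$ be as in Lemma \ref{lem:omega}. There is a dense set of $b\in\calB^3$ such that $g^{\omega,b}_{\sigma,0}$ has simple spectrum for all but countably many $\sigma$.
\end{lemma}

\begin{proof}
Gradients, divergences and norms are taken with respect to $g=e^{2\omega}g_\can$. For a smooth invariant function $a$ define
\[
K_a\varphi:=2a\langle ds,d\varphi\rangle+\varphi\dv(a\grad s).
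\]
This is a skew-symmetric operator which acts only on the variable in $Y$. By \eqref{eq:energy} the Laplacian of $g^{\omega,b}_{\sigma,0}$ is $\Delta_g+\sigma P+\sigma^2Q$ with
\[
P=-\sum_kK_{b_k}L_k,\qquad Q=-|ds|^2\sum_{k,l}b_kb_lL_kL_l .
\]
Both operators preserve the isotypic components.

Fix an eigenvalue $\lambda$ of $\Delta_g$. Its eigenspace is $\varphi\otimes\calH_\ell$ for some $\ell$ and some unit vector $\varphi\in L^2(Y,\mu)$. Since $\langle K_a\varphi,\varphi\rangle=0$, we have $\Pi P\Pi=0$. On the $\ell$-th isotypic component $R$ acts as $R_\ell\otimes\Id$, with $R_\ell$ compact and self-adjoint on $L^2(Y,\mu)$. Using the skew-symmetry of $K_a$ once more, we find that \eqref{eq:second} acts on $\calH_\ell$ as $L_{C(b)}$, where $C(b):=(B(b_k,b_l))_{k,l}$ and $B$ is the symmetric bilinear form
\[
B(a,a'):=\int_Yaa'|ds|^2\varphi^2\,d\mu-\langle R_\ell K_a\varphi,K_{a'}\varphi\rangle_{L^2(Y,\mu)} .
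\]
Note that $B$ is continuous in the $C^1$-topology.

We claim that $B$ is positive definite on some three-dimensional subspace of $\calB$. Let $\psi:=v_0/|v|$, so that $\langle ds,d\psi\rangle=0$ where $v\ne0$. Choose a smooth function $\chi\ne0$ on $Y$ with compact support in the open dense set where $v$, $\varphi$, $ds$ and $d\psi$ do not vanish, and set $a_m:=\chi\cos(m\psi)$. Then $K_{a_m}\varphi=\cos(m\psi)K_\chi\varphi$. By the Riemann--Lebesgue lemma this tends weakly to zero in $L^2(Y,\mu)$ as $m\to\infty$, and so $R_\ell K_{a_m}\varphi\to0$ in norm. Applying the same lemma to the first term of $B$, we obtain
\[
\lim_{m\to\infty}B(a_{km},a_{lm})=\frac{\delta_{kl}}2\int_Y\chi^2|ds|^2\varphi^2\,d\mu\qquad(k,l=1,2,3).
\]
Hence $B$ is positive definite on the span of $a_m,a_{2m},a_{3m}$ for large $m$. Approximating these three functions by elements of $\calB$ proves the claim.

By the claim, every positive definite $3\times3$ matrix has the form $C(b)$ with $b\in\calB^3$. Lemma \ref{lem:top} now shows that the discriminant of the characteristic polynomial of $L_{C(b)}$ on $\calH_\ell$ does not vanish for all $b$. It is a continuous polynomial function on $\calB^3$, so it is non-zero on an open dense set. Intersecting these sets for all eigenvalues $\lambda$, we get a dense set of $b$ to which Proposition \ref{prop:branches} applies.
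\end{proof}

\begin{proposition}\label{prop:simple}
If $g^{\omega,b}_{\sigma,0}$ has simple spectrum, then so does $g^{\omega,b}_{\sigma,t}$ for all but countably many $t$.
\end{proposition}

\begin{proof}
The metrics $g^{\omega,b}_{\sigma,t}$ have a common density, and by \eqref{eq:energy} their Laplacians are quadratic polynomials in $t$. So Proposition \ref{prop:branches} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-isometry}\label{sec:nonisometry}
We distinguish the metrics of Proposition \ref{prop:isospectral} by the isometry invariant
\[
I^{\omega,b}(\sigma,t):=\int_{S^n}\bigl(\scal(g^{\omega,b}_{\sigma,t})-n(n-1)\bigr)^2\dvol_{g^{\omega,b}_{\sigma,t}} .
\]
The metric and its inverse are polynomial in $(\sigma,t)$, and the density does not depend on $(\sigma,t)$. Hence $I^{\omega,b}$ is a polynomial in $(\sigma,t)$ whose coefficients depend continuously on $(\omega,b)\in\calB\times\calB^3$. Let $\Gamma(\omega,b)$ be the coefficient of $\sigma^3t$.

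\subsection{The scalar curvature}
Let $\omega=0$. Then $g=g_\can=h+\rho^2g_S$ on $Y\times S^2$. For each $(\sigma,t)$ the projection to $(Y,h)$ is a Riemannian submersion with respect to $g^{0,b}_{\sigma,t}$. Its fibres carry the metric $\rho^2g_S$, and the horizontal lift of $V\in TY$ is
\begin{equation}\label{eq:lift}
\widetilde V=V+\sigma\,ds(V)\sum_kb_kL_k+t\rho^2\sum_i\theta_i(V)X_i .
\end{equation}
Let $T$ be the second fundamental form of the fibres and $N$ its trace. Let $\Omega(V,V')$ be the vertical part of $[\widetilde V,\widetilde V']$, and let $|\Omega|^2$ be the sum of $|\Omega(V_a,V_c)|^2$ over $a<c$ for an orthonormal frame $(V_a)$ of $Y$. O'Neill's formula (\cite[9.37]{besse}, written with the divergence on the total space) reads
\begin{equation}\label{eq:oneill}
\scal=\scal(h)+\frac2{\rho^2}-\frac12|\Omega|^2-|T|^2+|N|^2+2\dv N .
\end{equation}

\begin{lemma}\label{lem:scal}
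Assume that $b$ depends only on $v$, and set $w_i:=(E_ib_1,E_ib_2,E_ib_3)\in\R^3$. As a polynomial in $(\sigma,t)$, the function $\scal(g^{0,b}_{\sigma,t})-n(n-1)$ has no constant or linear terms. Its coefficients of $\sigma^2$ and $\sigma t$ on $Y\times S^2$ are
\[
S_{20}=-2\rho^2(1-s)\sum_j|w_j\times x|^2,\qquad
S_{11}=4\rho^4(1-2s)\sum_i\langle w_i\times x,A_ix\rangle .
\]
\end{lemma}

\begin{proof}
The $\widetilde V$-component of $T$ is $-\frac12$ times the Lie derivative of the fibre metric along $\widetilde V$. Since the $L_k$ are Killing fields of $g_S$, this component equals
\[
-\,d\log\rho(V)\,\rho^2g_S-\frac t2\rho^4\sum_i\theta_i(V)\,\mathcal L_{X_i}g_S .
\]
As $d\rho$ is orthogonal to the $\theta_i$, both $|T|^2$ and $|N|^2$ are independent of $\sigma$ and consist of a constant term and a $t^2$-term. By \eqref{eq:Xi}, $N$ is the horizontal lift of $-2\grad_h\log\rho+3t\sum_ip_iE_i$. With \eqref{eq:lift} and \eqref{eq:Ei} this gives
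\[
N=-2\grad_h\log\rho-2\sigma\langle ds,d\log\rho\rangle\sum_kb_kL_k+3t\sum_ip_iE_i+3t^2s\sum_ip_iZ_i .
\]
The divergence is taken with respect to the round density. The second and third summands are divergence free, because each of their terms is a Killing field of $g_\can$ multiplied by a function which is constant along it. For $\sigma=t=0$ the scalar curvature is $n(n-1)$ and $\Omega=0$. So \eqref{eq:oneill} becomes
\[
\scal(g^{0,b}_{\sigma,t})=n(n-1)-\tfrac12|\Omega|^2+t^2\Theta
\]
with a function $\Theta$ which does not depend on $(\sigma,t)$. By \eqref{eq:lift}, $\Omega$ is equal to $\sigma\Omega_1+t\Omega_2$ plus terms of degree two in $(\sigma,t)$, where
\[
\Omega_1=\sum_k(db_k\wedge ds)\otimes L_k,\qquad\Omega_2=\sum_id(\rho^2\theta_i)\otimes X_i .
\]
Hence there are no constant or linear terms, $S_{20}=-\frac12|\Omega_1|^2$ and $S_{11}=-\langle\Omega_1,\Omega_2\rangle$.

It suffices to compute these where $s\ne0$. The forms $\eta_j:=\theta_j/s$ are the pull-backs of a coframe of $S^3$ under $v/|v|$. They satisfy $\langle\eta_i,\eta_j\rangle=\delta_{ij}/s$ and are orthogonal to $ds$ and $d\rho$. We have
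\[
db_k\wedge ds=\sum_j(E_jb_k)\,\eta_j\wedge ds,\qquad
d(\rho^2\theta_i)=d(\rho^2s)\wedge\eta_i+\rho^2s\,d\eta_i,
\]
and $d\eta_i$ is a combination of the forms $\eta_j\wedge\eta_l$. On the unit sphere $|ds|^2=4s(1-s)$ and $\langle ds,d\rho^2\rangle=-4s\rho^2$, so $\langle ds,d(\rho^2s)\rangle=4s\rho^2(1-2s)$. It follows that
\begin{align*}
\langle db_k\wedge ds,db_l\wedge ds\rangle&=4(1-s)\sum_j(E_jb_k)(E_jb_l),\\
\langle db_k\wedge ds,d(\rho^2\theta_i)\rangle&=-4\rho^2(1-2s)E_ib_k .
\end{align*}
Finally, $\sum_k(E_jb_k)L_k(x)=w_j\times x$, this vector is orthogonal to $x$, and the fibre metric is $\rho^2g_S$. This gives the two formulas.
\end{proof}

\begin{proposition}\label{prop:gamma}
For $b^0:=\bigl(0,\,(1-2s)v_0v_1,\,v_0\bigr)$ we have $\Gamma(0,b^0)>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:scal}, $\Gamma(0,b^0)=2\int_{S^n}S_{20}S_{11}\dvol_\can$. For fixed $y\in Y$ the quadratic form $F(x):=\sum_i\langle w_i\times x,A_ix\rangle$ is traceless, since the $A_i$ are symmetric and $x\mapsto w_i\times x$ is skew-symmetric. For a traceless quadratic form $F$ and $w\in\R^3$, the mean value over $S^2$ of $F$ is $0$ and that of $\langle w,x\rangle^2F(x)$ is $\frac2{15}F(w)$. Thus the mean value of $|w\times x|^2F(x)$ is $-\frac2{15}F(w)$, and
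\[
\Gamma(0,b^0)=\frac{32}{15}\int_{S^n}\rho^6(1-s)(1-2s)\,J\dvol_\can,\qquad
J:=\sum_{i,j}\langle w_i\times w_j,A_iw_j\rangle .
\]

Set $f:=v_0v_1$. Since $E_js=0$, we have $w_j=(0,(1-2s)E_jf,E_jv_0)$. So $w_i\times w_j$ is a multiple of $e_1$. Because $A_1e_1=e_3$, $A_2e_1=0$ and $A_3e_1=-\frac23e_1$, only the terms with $i=1$ contribute to $J$, and
\[
J=(1-2s)\Bigl((E_1f)\sum_j(E_jv_0)^2-(E_1v_0)\sum_j(E_jf)(E_jv_0)\Bigr).
\]
Now $E_1v_0=-v_1$, $E_1f=v_0^2-v_1^2$ and $\sum_j(E_jv_a)(E_jv_c)=s\delta_{ac}-v_av_c$. Hence the large bracket equals
\[
(v_0^2-v_1^2)(s-v_0^2)+v_1^2(s-2v_0^2)=v_0^2(v_2^2+v_3^2).
\]
We conclude that
\[
\Gamma(0,b^0)=\frac{32}{15}\int_{S^n}\rho^6(1-s)(1-2s)^2v_0^2(v_2^2+v_3^2)\dvol_\can>0 .\qedhere
\]
\end{proof}

\subsection{Proof of the theorem}
Let $\mathcal U$ be an open $C^\infty$-neighbourhood of $g_\can$. By Proposition \ref{prop:gamma} and the continuity of $\Gamma$, we can choose $\omega$ as in Lemma \ref{lem:omega} such that $e^{2\omega}g_\can\in\mathcal U$ and $\Gamma(\omega,b^0)\ne0$. Then we choose $b$ as in Lemma \ref{lem:b} so close to $b^0$ that $\Gamma(\omega,b)\ne0$.

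The coefficient of $t$ in $I^{\omega,b}(\sigma,t)$ is now a non-zero polynomial in $\sigma$. Hence there is a $\sigma$ at which this polynomial does not vanish and for which $g^{\omega,b}_{\sigma,0}$ lies in $\mathcal U$ and has simple spectrum. For this $\sigma$ we have $I^{\omega,b}(\sigma,t)\ne I^{\omega,b}(\sigma,-t)$ for all but finitely many $t$. Together with Propositions \ref{prop:isospectral} and \ref{prop:simple}, this shows that for all sufficiently small $t$ outside a countable set the real analytic metrics
\[
g_+:=g^{\omega,b}_{\sigma,t},\qquad g_-:=g^{\omega,b}_{\sigma,-t}
\]
lie in $\mathcal U$, are isospectral, have simple spectrum and are not isometric.

An isometry between connected open subsets of two complete, simply connected, real analytic Riemannian manifolds extends to a global isometry (\cite[Chapter VI, Corollary 6.4]{kn}). So no non-empty open subset of $(S^n,g_+)$ is isometric to an open subset of $(S^n,g_-)$.

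Since the spectrum is simple, an isometry of $g_\pm$ multiplies each eigenfunction by $1$ or $-1$, and so its square is the identity. The isometry group is a compact Lie group and is therefore finite. On a simply connected real analytic Riemannian manifold every Killing field on a connected open set extends to a global Killing field (\cite{nomizu}). Hence $g_+$ and $g_-$ have no non-zero local Killing fields. \qed

\end{document}
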